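\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\E}{\mathbb E}\newcommand{\bbP}{\mathbb P}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}\newcommand{\1}{\mathbf 1}
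\newcommand{\ze}{\zeta}\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}\newcommand{\ho}{\hat\omega}
\newcommand{\sP}{\sigma_{\rm PPP}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Universality of Mott's law]{Universality of Mott's law, prefactor included}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the variable range hopping (v.r.h.) resistor network on a Poisson point process in dimension $d\geq2$, A.~Faggionato derived Mott's law on the logarithmic scale and predicted that the same exponent governs many other point processes. We prove that the conductivity itself is universal: divided by the conductivity of the Poisson network with the same intensity, the conductivity matrix converges to the identity at low temperature. This holds for point processes with finite range of dependence and an exponential moment, for which we find the optimal rate of convergence. It also holds for crystals and for perturbed and diluted lattices and, when $d\geq3$, for every stationary point process whose counts in cubes obey a Bernstein inequality. For all these media Mott's law holds with one and the same prefactor.
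\end{abstract}

\maketitle

\section{Introduction}

At low temperature, conduction in a doped semiconductor is due to electrons which jump, with the help of phonons, between states localized at the impurities. Following \cite{MA,AHL}, one models the impurities by a simple point process (SPP) on $\R^d$, attaches to its points i.i.d.\ energy marks $E_x$ with law $\nu$, and joins any two points by a filament of conductance
\begin{equation}\label{cond}
c_{x,y}:=\exp\big\{-|x-y|-\beta(|E_x|+|E_y|+|E_x-E_y|)\big\}\,,
\end{equation}
where $\beta$ is the inverse temperature. We write $\sigma(\beta)$ for the conductivity matrix of this v.r.h.\ resistor network. It equals $\rho D(\beta)$, where $\rho$ is the intensity of the SPP and $2D(\beta)$ is the diffusion matrix of Mott's random walk \cite{Fhom,F}. Suppose that $d\geq2$ and that near the origin $\nu$ has density proportional to $|E|^\alpha$. Mott's law \cite{Mott,SE} states that
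\begin{equation}\label{mott}
\sigma(\beta)\approx A(\beta)\,e^{-\kappa\ze}\,,\qquad \ze:=\beta^{\frac{\alpha+1}{\alpha+1+d}}\,,
\end{equation}
with a subexponential prefactor matrix $A(\beta)$. The number $\ze$ is the order of magnitude of the relevant hopping lengths.

Bounds of the form \eqref{mott}, with two different constants in place of $\kappa$, were proved in \cite{FSS,FM}. For a Poisson point process (PPP), Faggionato \cite{F} showed that $\ze^{-1}\ln\sigma(\beta)\to-\kappa$ and expressed $\kappa$ through a percolation threshold. When the marks take both signs, her proof is completed by the crossing estimates of Faggionato and Hartarsky \cite{FH}. Real impurities are not Poissonian: they have a hard core, or they occupy the sites of a crystal. It is shown in \cite[Section~8]{F} that, for an ergodic SPP, the points of low energy converge to a PPP once lengths are divided by $\ze$. On this ground it is argued there, heuristically, that $\kappa$ should be the same for many SPPs with a given intensity.

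We prove this prediction in a much stronger form. If $\sP(\beta)$ is the scalar conductivity of the Poisson network with the same $\rho$ and $\nu$, then
\begin{equation}\label{univ}
\lim_{\beta\to+\infty}\frac{\sigma(\beta)}{\sP(\beta)}=\I\,.
\end{equation}
Thus the prefactor is universal, multiplicative constant included, and conduction becomes isotropic even in an anisotropic crystal. Weak convergence to a PPP is far from sufficient for \eqref{univ}. Indeed, a relative change of order $1/\ze$ in the intensity changes $e^{-\kappa\ze}$ by a constant factor, and a unit displacement of a point can do the same to its conductances.

\smallskip
The precise statements are in Section~\ref{MR}. They can be summarized as follows.

$\bullet$ {\bf Theorem~\ref{teoA}, Proposition~\ref{sharp}.} For SPPs with finite range of dependence and an exponential moment, \eqref{univ} holds with error $O(\ze^{1-d})$. This rate is optimal in every dimension.

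$\bullet$ {\bf Theorem~\ref{teoB}, Proposition~\ref{crit}.} The limit \eqref{univ} holds for stationary perturbations of a lattice with exponential moments, and for their independent thinnings. No mixing is required. This covers all periodic sets and, for $d\geq3$, all stationary SPPs whose counts in cubes are at least as concentrated as Poisson variables.

$\bullet$ {\bf Corollary~\ref{cor}.} All these SPPs satisfy $\sigma(\beta)\sim\mathsf A(\kappa\ze)e^{-\kappa\ze}\,\I$. The subexponential function $\mathsf A$ depends only on $d$, on $\alpha$, and on whether the marks near the origin take one sign or both.

\smallskip
The proof of \eqref{univ} uses neither the value of $\kappa$ nor any result on percolation near its threshold. Its core is an influence bound (Proposition~\ref{AG}). Consider a box of side of order $\ze$, and the change in dissipated energy between emptying it and short-circuiting it. Summed over the boxes, this change is on average at most $C\ze$ times the total energy. We prove this by a local modification in the spirit of Aizenman and Grimmett \cite{AG}. Combined with Chen's decoupling for Poisson approximation \cite{Chen}, it gives Theorem~\ref{teoA}.

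Lattices need a second idea. We show that, apart from a negligible amount, the energy dissipated at a point comes from a single filament, and that this filament can be identified without knowing the exact positions of the points. We then couple the two media so that each point moves almost orthogonally to its own filament.

We do not compute the function $\mathsf A$: our results reduce that problem to the Poisson case. We also leave open the rate in Theorem~\ref{teoB}, and the case of planar SPPs which have both infinite range of dependence and fluctuations of Poisson size.

\smallskip
{\bf Outline of the paper}. Section~\ref{prel} fixes the setting and Section~\ref{MR} states the results. In Section~\ref{red} we replace the v.r.h.\ network by a reduced one, which is analyzed on a torus in Sections~\ref{apriori} and~\ref{infl}. Section~\ref{back} compares the two networks in infinite volume. The main results are proved in Sections~\ref{proofA} and~\ref{proofB} and in Appendix~\ref{app}.

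\section{The conductivity matrix and Mott's law for the PPP}\label{prel}

Throughout, $d\geq2$. We write $\ho$ for a SPP, seen both as a set and as a counting measure, and $\om$ for $\ho$ with i.i.d.\ marks of law $\nu$. It is convenient to allow $\nu$ to have an atom at $\infty$. A point with infinite mark has zero conductances, so such an atom amounts to an independent thinning. Given a random family of nonnegative terms, attached to points or pairs of points and stationary under a lattice of translations, $\langle\sum\cdots\rangle$ denotes their expected sum per unit volume.

\begin{Definition}[Conductivity matrix]
Let $\ho$ be a stationary SPP such that $\E[\ho([0,1]^d)^2]<\infty$. Then $\sigma(\beta)$ is the symmetric matrix satisfying, for $a\in\R^d$,
\begin{equation}\label{var}
a\cdot\sigma(\beta)a=\inf_f\Big\langle\sum_{\{x,y\}\subset\ho}c_{x,y}\big(a\cdot(y-x)+f(y)-f(x)\big)^2\Big\rangle\,,
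\end{equation}
where $f(x)$ ranges over the bounded measurable functions of $\om$ seen from $x$.
\end{Definition}

By Campbell's formula, $\sigma(\beta)=\rho D(\beta)$ with $D(\beta)$ as in \cite[Section~3]{F}. See \cite{Fhom} for its identification with the limit of finite volume conductivities. For the PPP it is a multiple of the identity, denoted by $\sP(\beta)\I$.

\begin{Remark}\label{ext}
The infimum in \eqref{var} does not change if $f$ is any random field which is jointly stationary with $\om$ under a lattice of translations. Indeed, a uniform random shift restores full stationarity, a field of finite energy can be truncated by dominated convergence, and conditioning on $\om$ lowers the energy by Jensen's inequality. We use \eqref{var} also for SPPs which are only $\Z^d$--stationary.
\end{Remark}

Fix $\alpha\geq0$. As in \cite{F}, we write $\nu\in\cV_\alpha^+$, respectively $\nu\in\cV_\alpha$, if in a neighborhood of the origin $\nu$ has density $(\alpha+1)C_\nu^{-\alpha-1}E^\alpha\1(E\geq0)$, respectively $\frac12(\alpha+1)C_\nu^{-\alpha-1}|E|^\alpha$, for some $C_\nu>0$. In each of the two cases, let $\nu_*$ be the probability measure which has this density on all of $[-1,1]$, with $C_\nu=1$. Consider a PPP with marks of law $\nu_*$, and join $x$ to $y$ when $c_{x,y}\geq e^{-1}$ at $\beta=1$. We call $\lambda_c^*\in(0,\infty)$ the critical intensity for percolation of this graph.

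\begin{Fact}[A.~Faggionato {\cite[Section~7]{F}}; for $\cV_\alpha$, together with \cite{FH}]\label{fact}
Let $\nu\in\cV_\alpha^+\cup\cV_\alpha$. For the PPP with intensity $\rho$,
\[
\lim_{\beta\to+\infty}\ze^{-1}\ln\sP(\beta)=-\kappa\,,\qquad \kappa:=\big(\lambda_c^*C_\nu^{\alpha+1}/\rho\big)^{\frac1{\alpha+1+d}}\,.
\]
\end{Fact}

This fact is used only in Corollary~\ref{cor}.

\section{Main results}\label{MR}

\begin{Definition}[Class $\cW_\alpha$]
We write $\nu\in\cW_\alpha$ if, in a neighborhood of the origin, $\nu$ has a density lying between two positive multiples of $|E|^\alpha$, or between two positive multiples of $E^\alpha\1(E\geq0)$.
\end{Definition}

This class contains $\cV_\alpha^+\cup\cV_\alpha$. Below, $\sP(\beta)$ always refers to the same intensity and the same $\nu$ as $\sigma(\beta)$.

\begin{Definition}[Finite range SPP]
We say that $\ho$ is a \emph{finite range SPP} with intensity $\rho\in(0,\infty)$ if
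\begin{itemize}
\item[(i)] it is $\Z^d$--stationary, with intensity measure $\rho\,dx$;
\item[(ii)] for some $R_0<\infty$, its restrictions to any two Borel sets at distance larger than $R_0$ are independent;
\item[(iii)] $\E[\exp\{c\,\ho([0,1]^d)\}]<\infty$ for some $c>0$.
\end{itemize}
\end{Definition}

Examples are the PPP, the Mat\'ern hard-core and cluster processes, and the \emph{jittered lattice}, which has one independent uniform point in each cube $z+[0,1)^d$, $z\in\Z^d$.

\begin{Theorem}[Universality for finite range SPPs]\label{teoA}
Let $\nu\in\cW_\alpha$ and let $\ho$ be a finite range SPP. There is $C<\infty$ such that, for $\beta$ large,
\[
\Big\|\frac{\sigma(\beta)}{\sP(\beta)}-\I\Big\|\leq C\ze^{1-d}=C\beta^{-\frac{(d-1)(\alpha+1)}{\alpha+1+d}}\,.
\]
\end{Theorem}

\begin{Proposition}[Optimality of the rate]\label{sharp}
Let $\nu$ be uniform on $[0,1]$. Let $\ho$ be the union of a PPP and of its translate by a unit vector. There is $c>0$ such that $\sigma(\beta)\leq(1-c\,\ze^{1-d})\,\sP(\beta)\,\I$ for $\beta$ large.
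\end{Proposition}

These two results are proved in Section~\ref{proofA}. We now turn to SPPs with long range order or long range correlations.

\begin{Definition}[Perturbed lattice]
A SPP is a \emph{perturbed lattice} if it has the law of $\sum_{z\in\Z^d}\delta_{r_0(z+\Delta_z+U)}$. Here $r_0>0$, $(\Delta_z)_{z\in\Z^d}$ is a stationary $\R^d$--valued field such that $\E[e^{\lambda|\Delta_0|}]<\infty$ for all $\lambda>0$, and $U$ is independent of $\Delta$ and uniform on $[0,1)^d$.
\end{Definition}

The dependence between the displacements $\Delta_z$ is arbitrary.

\begin{Theorem}[Universality for perturbed lattices]\label{teoB}
Let $\nu\in\cW_\alpha$. If $\ho$ is a perturbed lattice, or an independent thinning of one with positive intensity, then \eqref{univ} holds.
\end{Theorem}

\begin{Proposition}\label{crit}
A stationary SPP with intensity $\rho\in(0,\infty)$ is a perturbed lattice in each of the following cases:
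\begin{itemize}
\item[(i)] a.s.\ there is a bijection from $\rho^{-1/d}\Z^d$ onto $\ho$ whose displacements are bounded by a deterministic constant;
\item[(ii)] there are $c,C>0$ and $a_2>a_1\geq1$ such that, for all $\ell\geq1$ and $\delta\in(0,1]$,
\begin{equation}\label{conc}
\bbP\big(|\ho([0,\ell)^d)-\rho\ell^d|\geq\delta\rho\ell^d\big)\leq C\exp\{-c\,\delta^{a_1}\ell^{a_2}\}\,.
\end{equation}
\end{itemize}
\end{Proposition}

Theorem~\ref{teoB} is proved in Section~\ref{proofB}, and Proposition~\ref{crit} in Appendix~\ref{app}. Item (i) applies to every randomly translated periodic set (see e.g.\ \cite{La}). Hence Theorem~\ref{teoB} covers impurities placed independently at the sites of any crystal. Bernstein's inequality is \eqref{conc} with $a_1=2$ and $a_2=d$, which is allowed for $d\geq3$. It holds, for instance, for all stationary determinantal processes with Hermitian kernel, since their counts are sums of independent Bernoulli variables \cite{HKPV}.

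\begin{Corollary}[Mott's law with a universal prefactor]\label{cor}
Fix $d$, $\alpha$ and one of the classes $\cV_\alpha^+$, $\cV_\alpha$. There is a function $\mathsf A$, with $\ln\mathsf A(z)=o(z)$ as $z\to+\infty$, such that
\[
\sigma(\beta)=\rho D(\beta)=\mathsf A(\kappa\ze)\,e^{-\kappa\ze}\,\big(\I+o(1)\big)\qquad\text{as }\beta\to+\infty
\]
for every $\nu$ in that class and every SPP as in Theorem~\ref{teoA} or Theorem~\ref{teoB}. Here $\kappa$ is the constant of Fact~\ref{fact}.
\end{Corollary}

\section{The reduced network}\label{red}

From now on $\nu\in\cW_\alpha$, $\beta$ is large and $a$ is a unit vector. We set $t_x:=2\beta E_x$ and call also $t_x$ the mark of $x$. Then
\[
c_{x,y}=e^{-\xi_{xy}}\,,\qquad \xi_{xy}:=|x-y|+\diam\{0,t_x,t_y\}\,.
\]
Note that $(\ze/\beta)^{\alpha+1}=\ze^{-d}$. Hence, for fixed $\lambda>0$ and $\beta$ large, $\bbP(|t_x|\leq\lambda\ze)$ is comparable to $\lambda^{\alpha+1}\ze^{-d}$, with constants depending only on $\nu$.

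We use a small constant $c_0\in(0,1)$, a large constant $K_1\geq1$ and a large integer $K$, all chosen in Section~\ref{apriori}. Let $\ell$ be any integer in $[K_1\ze,2K_1\ze]$ and put
\[
n:=K\ell\,,\qquad h:=\exp\{-\ze^{5/2}\}\,.
\]
The tiles of $\R^d$ given by the translates of $[0,1)^d$, $[0,\ell)^d$ and $[0,n)^d$ are called \emph{unit cubes}, \emph{blocks} and \emph{cells}, respectively. Given a cell $Q$, $B_r=B_r(Q)$ is the cube made of $(2r+1)^d$ cells and centered at $Q$. Radii are rounded up to integers. Two cells are \emph{neighbors} if their closures meet. A point $x$ is \emph{low} if $|t_x|\leq K\ze$. This event has a probability $p$ of order $\ze^{-d}$.

We will interpolate between two independent finite range SPPs $\ho_0,\ho_1$ with the same intensity. A unit cube is \emph{crowded} for $\ho_i$ if it contains more than $\ze^{10}$ of its points. Let $\pi_i$ be $\ho_i$ with its crowded cubes emptied. Given $\theta\in[0,1]$, let $\pi$ be obtained by keeping independently each point of $\pi_1$ with probability $\theta$ and each point of $\pi_0$ with probability $1-\theta$. Finally, let $\eta$ be the set of low points of $\pi$, with their marks. The case of a single SPP corresponds to $\theta=1$.

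A random variable is \emph{determined in} $B$ if it is a function of the points, marks and coin tosses in $B$. Variables determined in sets at distance larger than $R_1:=R_0+2\sqrt d$ are independent. The constants $c,C>0$ may change from line to line. They never depend on $\beta,\theta,a$, on the choice of $\ell$, or on the size $L$ introduced below.

\begin{Definition}[Reduced network]
The nodes are the points of $\eta$ and one \emph{hub} at the center of each cell. There are two kinds of edges.
\begin{itemize}
\item Two points $x,y\in\eta$ in equal or neighboring cells are joined by a \emph{filament} of conductance $\min\{e^{-c_0\ze},e^{-\xi_{xy}}\}$. The filament is \emph{strong} if $\xi_{xy}\leq c_0\ze$, and \emph{regular} otherwise.
\item \emph{Links} of conductance $h$ join each point to the hub of its cell, and each hub to the $2d$ nearest hubs.
\end{itemize}
\end{Definition}

We write $c_b$ for the conductance of an edge $b$. Every cell meets at most $\ze^C$ edges, and every filament has conductance larger than $h$.

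In Sections~\ref{apriori} and~\ref{infl} we restrict $\eta$ to $[0,L)^d$, with $L$ a multiple of $n$, and build the network on the torus $\R^d/L\Z^d$. For given $\beta$, $L$ is as large as needed. The above independence property remains true for the distance on the torus. No translation invariance on the torus is used. We set
\[
F=F(\eta):=\min\cD(u)\,,\qquad \cD(u):=\sum_bc_b(\nabla_bu)^2\,.
\]
The sum is over the edges of the torus, and the minimum is over the functions $u$ on the periodically extended network such that $u(x)-a\cdot x$ is periodic. We write $\cD(\cdot,\cdot)$ for the associated bilinear form. From now on $u$ is the minimizer, so that $\cD(u,\phi)=0$ for every periodic $\phi$. The energy $F$ does not decrease if a point is added, or if some $|t_x|$ is lowered while the sign of $t_x$ is kept.

We put $\cE_b:=c_b(\nabla_bu)^2$. For a union of cells $B$, $\cE(B)$ is the sum of $\cE_b$ over the edges with an endpoint in $B$. Moreover, $V_\phi(B)$ is the sum of $(\nabla_b\phi)^2$ over the \emph{links} with an endpoint in $B$, and $V:=V_u$. We refer to \cite{LP} for the basic facts on electrical networks.

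\section{A priori bounds on the potential}\label{apriori}

Let $A$ be a union of cells. Write $\cD=\cD^\circ+\cA$, where $\cA$ collects the filaments with an endpoint in $A$, and let $u^\circ$ minimize $\cD^\circ$. Pendant nodes carry no current, hence $\cD^\circ(u^\circ)=F(\eta\setminus A)$. We claim that
\begin{equation}\label{remove}
F(\eta)-F(\eta\setminus A)=\cD^\circ(u-u^\circ)+\cA(u)\leq\min\big\{\cA(u^\circ),\ \ze^Ch^{-1}\cA(u)\big\}\,.
\end{equation}
The identity and the first bound follow from the minimality of $u^\circ$ and of $u$. The endpoints of a filament are joined by at most $d+2$ links, so $\cA\leq\ze^Ch^{-1}\cD^\circ$. The second bound then follows from $\cD^\circ(u-u^\circ)=-\cA(u,u-u^\circ)$ and the Cauchy--Schwarz inequality.

The next lemma shows that the energy cannot concentrate on very rare local configurations. We write $B^+$ for the union of $B$ and of its neighboring cells.

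\begin{Lemma}\label{rare}
Let $B$ be a union of cells and let $W\geq0$ be determined in $B$. Then $\E[W\cE(B)]\leq h^{-3}\,\E[W]\,\E[\cE(B^{++})]$.
\end{Lemma}

\begin{proof}
Take $A=B^+$. The two bounds in \eqref{remove} give, respectively,
\begin{align*}
\cE(B)&\leq\cA(u)+2\cD^\circ(u-u^\circ)+2hV_{u^\circ}(B)\leq\ze^CV_{u^\circ}(B^{++})\,,\\
hV_{u^\circ}(B^{++})&\leq2\cE(B^{++})+2\cD^\circ(u-u^\circ)\leq\ze^Ch^{-1}\cE(B^{++})\,.
\end{align*}
To conclude, note that $V_{u^\circ}(B^{++})$ is a function of $\eta\setminus B^+$ and is thus independent of $W$.
\end{proof}

\begin{Lemma}\label{drops}
One can choose $c_0$, $K_1$ and a constant $C_1$, all independent of $K$, such that for every $K$ and for $\beta$ large
\begin{align}
\E\sum_{b\ {\rm strong}}(\nabla_bu)^2&\leq e^{-c_0\ze}\,\E F\,,\label{strong}\\
\E\sum_{b\ {\rm link}}(\nabla_bu)^2&\leq e^{C_1\ze}\,\E F\,.\label{links}
\end{align}
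\end{Lemma}

\begin{proof}
Fix a cell $Q$ and set $r:=\ze^3$. In a tiling by cubes, a $*$--path is a sequence of cubes in which consecutive closures meet.

We start with \eqref{strong}. Consider the clusters formed by the filaments with $\xi_{xy}\leq4c_0\ze$. A cube of side $4c_0\ze$ contains a point with $|t_x|\leq4c_0\ze$ with probability $O(c_0^{d+\alpha+1})$. We take $c_0$ small and count $*$--paths of such cubes. We find that, outside an event determined in $B_r$ and of probability at most $Ce^{-r}$, all clusters meeting $Q$ lie in $B_{r-1}$. By Lemma~\ref{rare}, and since $h^{-4}e^{-r}\leq e^{-r/2}$, the exceptional events give a negligible contribution to \eqref{strong}.

Suppose then that $b=\{x,y\}$ is strong, that $u(x)>u(y)$, and that the cluster $\cC$ of $b$ lies in $B_{r-1}$. The net current out of $S:=\{z\in\cC:u(z)\geq u(x)\}$ vanishes, and all currents from $S$ to $\cC\setminus S$ are nonnegative. The edges leaving $\cC$ have conductance at most $e^{-4c_0\ze}$. Therefore
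\[
e^{-2c_0\ze}(\nabla_bu)^2\leq\Big(\sum_{f\text{ leaving }\cC}c_f|\nabla_fu|\Big)^2\leq\ze^Ce^{-4c_0\ze}\cE(B_r)\,.
\]
Summing over $b$ and $Q$ we get \eqref{strong}.

The proof of \eqref{links} has three steps. Put $C_0:=4\sqrt d\,K_1+2$ and $R:=e^{(C_0+1)\ze}$.

\smallskip
\emph{Step 1: a well conducting core.} Call a block \emph{good} if it contains a point of $\eta$ with $|t_x|\leq\ze$, and \emph{bad} otherwise. A block contains of the order of $\ell^d$ unit cubes at mutual distance larger than $R_1$. Hence the probability that it is bad is as small as we wish if $K_1$ is large. Let $\cU$ be the event that all $*$--clusters of bad blocks meeting $B_{3R}$ have diameter at most $rn/4$. It is determined in $B_{4R}$, and $\bbP(\cU^c)\leq CR^de^{-cr}$ by path counting. By Lemma~\ref{rare}, $\sum_Q\E[\1_{\cU^c}V(Q)]\leq\E F$. So we can assume that $\cU$ occurs.

Fill the holes of the bad $*$--clusters. The outer boundary of each of them is good and connected \cite{Ti}, so that paths can be rerouted around them. Hence the remaining blocks of $B_{2R}$ belong to one connected set $\cC$ of good blocks in $B_{3R}$. Every continuous curve in $B_{2R}$ with diameter at least $rn$ meets $\cC$. The \emph{core} $\cK$ is the set of points $x\in\eta\cap\cC$ with $|t_x|\leq\ze$. It is connected by filaments with conductance at least $e^{-C_0\ze}$, whence
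\begin{equation}\label{osc}
\max_{x,y\in\cK}(u(x)-u(y))^2\leq\ze^CR^de^{C_0\ze}\cE(B_{3R})\,.
\end{equation}

\emph{Step 2: the random walk hits the core.} Let $w(x)$ be the probability that the random walk on the network, started at $x$, leaves $B_R$ before visiting $\cK\cap B_R$. We show that $w\leq e^{-\ze^3/3}$ on $B_1$.

Call an edge $b$ \emph{internal} if its cluster, in the graph of the edges with conductance at least $c_b$, has diameter less than $3rn$. The connected components of the internal edges also have diameter less than $3rn$, as one sees by considering a weakest edge of the component. We claim that, if $b$ is not internal and $x\in B_{R-3r}$ is an endpoint of $b$, then
\begin{equation}\label{hardy}
c_b\,w(x)^2\leq\ze^Ce^{C_0\ze}\sum_{f\text{ within distance }2rn\text{ from }x}c_f(\nabla_fw)^2\,.
\end{equation}
It suffices to join $x$ to $\cK$, within that distance, by edges with conductance at least $e^{-C_0\ze}c_b$. If $b$ is a link, we use links. Otherwise we follow filaments with conductance at least $c_b$ from $x$ until we reach distance $rn$. One of the traversed segments $[y,z]$ meets a block of $\cC$. Let $k$ be a core point in that block. The cell of $k$ is equal to or a neighbor of the cell of $y$, and
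\[
\xi_{yk}\leq|y-z|+\sqrt d\,\ell+|t_y|+\ze\leq\xi_{yz}+C_0\ze\,.
\]
So we can end the path by going from $y$ to $k$. This proves \eqref{hardy}.

We now use Widman's hole-filling argument \cite{Wi}. Let $D_j$ be the energy of $w$ on the edges meeting $B_j$. For $10r\leq j\leq R-10r$, let $S$ consist of the nodes in $B_j$ and of their components of internal edges. No edge leaving $S$ is internal. The function $w\1_{S^c}$ has the same boundary values as $w$, hence no smaller energy. Together with \eqref{hardy}, this gives
\[
D_{j-10r}\leq\sum_{b=\{y,x\}:\ y\in S,\ x\notin S}c_b\,w(x)^2\leq\Lambda\,(D_{j+10r}-D_{j-10r})\,,\qquad\Lambda:=\ze^Ce^{C_0\ze}\,.
\]
Thus $D_{j-10r}\leq\frac{\Lambda}{1+\Lambda}D_{j+10r}$. Since $R/r\gg\Lambda\ze^3$ and $D_R\leq\ze^CR^d$, iteration yields $D_{20r}\leq e^{-\ze^3}$. Joining $x\in B_1$ to $\cK$ by links, we obtain $w(x)^2\leq\ze^Ch^{-1}e^{-\ze^3}$, which is enough.

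\smallskip
\emph{Step 3: conclusion.} The function $u$ is harmonic, and its squared oscillation on $B_{3R}$ is at most $\ze^CR^dh^{-1}\cE(B_{3R})$. By Step 2 and optional stopping, for $x\in B_1$ the value $u(x)$ is within $\cE(B_{3R})^{1/2}$ of the interval $[\min_\cK u,\max_\cK u]$. By \eqref{osc}, $V(Q)\leq\ze^CR^de^{C_0\ze}\cE(B_{3R})$. Summing over $Q$ gives \eqref{links} with $C_1:=(2d+1)(C_0+1)$.
\end{proof}

We now fix, once and for all, an integer $K\geq C_1+2$.

\begin{Lemma}\label{loss}
We have $\E\sum_{x\in\eta}\big(F(\eta)-F(\eta\setminus\{x\})\big)\leq C\ze\,\E F$.
\end{Lemma}

\begin{proof}
Condition on $\pi$, fix $x\in\pi$, and condition on the marks of the other points. Fix a sign which low marks can take. For $t\in[0,K\ze]$, let $\varphi(t)$ be the value of $F$ when $t_x$ has that sign and modulus $t$, and let $g(t)$ be the density of the mark at this value. As $\nu\in\cW_\alpha$, we have $\int_0^tg\leq C\ze g(t)$. The function $\varphi$ is Lipschitz and $0\leq-\varphi'(t)\leq\sum_{b\ni x}\cE_b$. By Fubini's theorem,
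\[
\int_0^{K\ze}\big(\varphi(t)-\varphi(K\ze)\big)g(t)\,dt\leq C\ze\int_0^{K\ze}\sum_{b\ni x}\cE_b\;g(t)\,dt\,.
\]
After averaging and summing over $x$, these terms contribute at most $C\ze\,\E F$.

When $|t_x|=K\ze$, the filaments at $x$ have conductance at most $e^{-K\ze}$. Take the minimizer $u^\circ$ for $\eta\setminus\{x\}$ and give $x$ the value of its hub. This shows that
\[
\varphi(K\ze)-F(\eta\setminus\{x\})\leq\ze^Ce^{-K\ze}V_{u^\circ}(B_1)\,,
\]
with $B_1$ centered at the cell of $x$. Now $u^\circ=u$ when $x$ is not low, an event of conditional probability at least $1/2$. By \eqref{links} and the choice of $K$, these terms contribute at most $\E F$.
\end{proof}

\section{The influence of a box}\label{infl}

Given a cell $Q$ and $r\geq1$, let $F^\sharp_r$ be the minimal energy when all nodes in $B_r$, hubs included, are required to have the same potential. We set
\[
H_r=H_r(Q):=F^\sharp_r-F(\eta\setminus B_r)\,.
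\]
Then $H_r$ increases with $r$ and is a function of $\eta\setminus B_{r-1}$. Any two configurations which agree with $\eta$ outside $B_{r-1}$ have energies differing by at most $H_r$.

\begin{Proposition}[Influence bound]\label{AG}
We have $\sum_Q\E H_3(Q)\leq C\ze\,\E F$.
\end{Proposition}

\begin{proof}
Set $A_r:=\sum_Q\E H_r(Q)$. We will show that
\begin{equation}\label{rec}
A_r\leq e^{Cr^d}\ze\,\E F+e^{-r^d}A_{r+2}\qquad\text{for }3\leq r\leq\ze^{9/10}\,.
\end{equation}
Let us first conclude from \eqref{rec}. Let $\phi$ vanish outside $B_r$ and be such that $u+\phi$ equals, on all of $B_r$, the value of $u$ at a chosen node of $B_r$. Then
\begin{equation}\label{short}
F^\sharp_r\leq\cD(u+\phi)=F+\cD(\phi)\,.
\end{equation}
For $r\leq\ze$ we have $\cD(\phi)\leq\ze^CV(B_r)$. Together with \eqref{remove}, this gives $A_r\leq h^{-2}\E F$. Now iterate \eqref{rec} from $r=3$. The product of the factors $e^{-r^d}$ up to radius $j$ is at most $Ce^{-cj^{d+1}}$. Hence the terms containing $\ze\,\E F$ form a convergent series. The remainder is at most $C\exp\{-c\ze^{27/10}\}h^{-2}\E F\leq\E F$.

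It remains to prove \eqref{rec}. Divide each cell into a bounded number of equal \emph{small cubes} with diameter at most $c_0\ze/4$. Call $\pi$ \emph{typical} if each small cube of $B_r$ contains between $c\ze^d$ and $C\ze^d$ of its points. By Chernoff's bound, for suitable constants this fails with probability at most $Cr^de^{-c\ze^d}\leq\frac12e^{-r^d}$. Fix a typical $\pi$ and write $\E_\pi$ for the average over the marks. Let $N$ be the number of points of $\eta$ in $B_r$. Let $\cT$ be the event that each small cube of $B_r$ meets $\eta$. Let $\cS\subset\cT$ be the event that, in addition, $|t_x|\leq c_0\ze/4$ for all $x\in\eta\cap B_r$.

Sample first, for each point, the mark that it will have if it is low, and then decide which points are low. Both $H_r$ and $\1_\cT$ increase with the set of low points in $B_r$, and $\E_\pi\1_\cT\geq e^{-Cr^d}$. By Harris' inequality, $\E_\pi H_r\leq e^{Cr^d}\E_\pi[H_r\1_\cT]$. Next, condition on the set of low points and on their signs. Then $H_r$ is nonincreasing in each $|t_x|$ with $x\in B_r$, and each event $\{|t_x|\leq c_0\ze/4\}$ has probability at least $c$. Therefore, for any $N_0$,
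\begin{equation}\label{harris}
\E_\pi H_r\leq e^{Cr^d}\Big(C^{N_0}\,\E_\pi[H_r\1_\cS]+\E_\pi[H_r\1(N>N_0)]\Big)\,.
\end{equation}
We have $\E e^N\leq e^{Cr^d}$. Moreover, $H_r\leq H_{r+2}$, and $H_{r+2}$ is independent of the events determined in $B_r$. Take $N_0$ equal to a large multiple of $r^d$. Then the last term in \eqref{harris} and the atypical $\pi$ together contribute at most $e^{-r^d}\E H_{r+2}$ to $\E H_r$.

On $\cS$, the points of $\eta\cap B_r$ are connected by strong filaments, and every hub of $B_r$ is linked to one of them. So \eqref{short} gives
\begin{equation}\label{onS}
H_r\1_\cS\leq F(\eta)-F(\eta\setminus B_r)+\ze^C\Big(\sum_{b\subset B_r\ {\rm strong}}(\nabla_bu)^2+hV(B_r)\Big)\,.
\end{equation}
By Lemma~\ref{drops}, the last term has expected sum over $Q$ at most $\E F$.

Finally, for $\lambda\in[0,1]$, let $\psi(\lambda)$ be the mean of $F$ given $\pi$ when the points of $\pi\cap B_r$ are low with probability $\lambda p$ instead of $p$. By Russo's formula, $\psi'(\lambda)$ is $p$ times the sum, over these points, of the expected gain from making the point low. The gains are nonnegative. The law with parameter $\lambda$ has density at most $(1-p)^{-\pi(B_r)}\leq e^{Cr^d}$ with respect to the law with parameter $1$. Hence
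\[
\E_\pi\big[F(\eta)-F(\eta\setminus B_r)\big]=\int_0^1\psi'\leq e^{Cr^d}\psi'(1)=e^{Cr^d}\,\E_\pi\sum_{x\in\eta\cap B_r}\big(F(\eta)-F(\eta\setminus\{x\})\big)\,.
\]
Insert this in \eqref{onS} and \eqref{harris}, sum over $Q$ and apply Lemma~\ref{loss}. This gives \eqref{rec}.
\end{proof}

\subsection{Resonant filaments}
The rest of this section is not needed for Theorem~\ref{teoA}. We show that a filament dissipates little energy unless its resistance matches a resistance of the surrounding network.

Fix a cell $Q$. Call \emph{terminals} the points of $\eta\cap B_2$, and let $N$ be their number. Remove all filaments between terminals. Let $R^\circ(x,y)$ be the effective resistance in the remaining network on the torus, and put
\[
\Theta:=\{\ln R^\circ(x,y):x\neq y\text{ terminals}\}\,.
\]

\begin{Lemma}\label{reson}
Every regular filament $b=\{x,y\}$ with $x\in Q$ satisfies
\[
\cE_b\leq N^4H_3\,e^{-\dist(\xi_{xy},\Theta)}\,.
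\]
\end{Lemma}

\begin{proof}
Let $\cD^\circ$ be the energy form of the remaining network and $u^\circ$ its minimizer. Let $u^\sharp$ be the minimizer among the functions which are constant on the terminals. Then $\cD^\circ(u^\sharp-u^\circ)=\cD^\circ(u^\sharp)-\cD^\circ(u^\circ)\leq H_3$. For periodic $\phi$ set
\[
J(\phi):=\cD(u-u^\sharp,\phi)=-\cD^\circ(u^\sharp,\phi)=\cD^\circ(u^\circ-u^\sharp,\phi)\,.
\]
We have $J(\phi)^2\leq H_3\cD^\circ(\phi)$, and $J(\phi)=0$ if $\phi$ is constant on the terminals. Let $T$ be a minimal spanning tree of the complete graph on the terminals, for the weights $R^\circ$. Then $J(\phi)=\sum_{f\in T}J_f\nabla_f\phi$ for suitable numbers $J_f$.

Removing $f$ from $T$ splits the terminals into two sets $S,S'$. By minimality of $T$, $R^\circ(z,z')\geq R^\circ(f)$ for $z\in S$ and $z'\in S'$. Let $\phi_{zz'}$ be the equilibrium potential for $\cD^\circ$ which equals $1$ at $z$ and $0$ at $z'$. The function $\max_{z\in S}\min_{z'\in S'}\phi_{zz'}$ equals $\1_S$ on the terminals. Its energy is at most $\sum_{z,z'}\cD^\circ(\phi_{zz'})\leq N^2/R^\circ(f)$. Hence $J_f^2\leq N^2H_3/R^\circ(f)$.

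Now let $\phi$ be the potential of a unit current between the endpoints of $b$ in the full network, so that $\nabla_bu=\nabla_b(u-u^\sharp)=J(\phi)$. The maximum principle gives $|\nabla_f\phi|\leq1/c_b$. Reciprocity, the maximum principle and Rayleigh's monotonicity law give $|\nabla_f\phi|\leq R^\circ(f)$. Therefore
\[
\sqrt{\cE_b}\leq N\sqrt{H_3}\,\sum_{f\in T}\min\big\{c_bR^\circ(f),\,(c_bR^\circ(f))^{-1}\big\}^{1/2}\,.
\]
Since $c_b=e^{-\xi_{xy}}$ and $|T|<N$, the claim follows.
\end{proof}

We apply this lemma to the jittered lattice. Fix an integer $s\geq1$, take $\ell$ a multiple of $s$, and tile each block by \emph{$s$--cubes} of side $s$. A point of $\eta$ is \emph{solitary} if its $s$--cube contains no other point of $\eta$. Let $\eta^*$ be $\eta$ with each solitary point moved to the center of its $s$--cube, and let $\cF$ be the $\sigma$--algebra generated by $\eta^*$. Given $\cF$, the solitary points are independent and uniform in their $s$--cubes. We label them by these cubes.

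\begin{Definition}[Partner]\label{partner}
The \emph{partner} of a solitary point $x$ is the solitary point $y$, among those joined to $x$ by a filament, which maximizes $\E[\cE_{xy}\1(\xi_{xy}>c_0\ze)\,|\,\cF]$. Ties are broken by the lexicographic order of the relative positions of the $s$--cubes. If there is no candidate, $x$ has no partner. A filament is \emph{matched} if its endpoints are partners of each other.
\end{Definition}

\begin{Lemma}\label{matched}
For the jittered lattice the following holds, with $C$ independent of $s$.
\begin{itemize}
\item[(i)] If $\Phi(x,y)\geq0$ is bounded, symmetric and invariant under joint translations by $n\Z^d$, then
\[
\E\sum_{\{x,y\}\ {\rm regular}}\cE_{xy}\Phi(x,y)\leq C\,\E F\cdot n^{-2d}\int_{B_0}\int_{B_1}\Phi(x,y)\,dy\,dx\,.
\]
\item[(ii)] The expected energy of the regular unmatched filaments is at most $C_s\ze^{-1}\E F$.
\end{itemize}
\end{Lemma}

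\begin{proof}
Fix $Q$. Let $\cG$ be generated by $\eta\setminus B_1$ and by the numbers of points of $\eta$ in the cells of $B_1$. Once the filaments between terminals are removed, the points in $B_1$ are attached only to their hubs. Hence $\Theta$ is $\cG$--measurable, and so are $N$ and $H_3$. Label the points in each cell of $B_1$ at random. Given $\cG$, any $j\leq3$ of them have positions with joint density at most $2n^{-jd}$. Their marks are i.i.d., independent of the positions, with density at most $C/\ze$. Since $N$ is independent of $H_3$, Proposition~\ref{AG} gives
\begin{equation}\label{NH}
\sum_Q\E[N^kH_3]\leq C_k\,\ze\,\E F\qquad\text{for every }k\,.
\end{equation}

(i) Given $\cG$ and the positions, $\xi_{xy}$ has density at most $C/\ze$. Hence $e^{-\dist(\xi_{xy},\Theta)}$ has conditional mean at most $CN^2/\ze$. Apply Lemma~\ref{reson}, integrate over the positions and use \eqref{NH}.

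(ii) By \eqref{remove}, the filaments meeting $Q$ have total energy at most $H_3$. The event that $Q$ contains a point of $\eta$ which is not solitary is independent of $H_3$, and has probability at most $C_s\ze^{-d}$. So the filaments with a non-solitary endpoint contribute at most $C_s\ze^{1-d}\E F$.

It remains to bound the energy of the regular filaments from a solitary $x\in Q$ to the solitary points other than its partner. By Definition~\ref{partner}, we get an upper bound if we replace the partner by any other $\cF$--measurable choice $z$. Put $\delta_{xy}:=\dist(\xi_{xy},\Theta)$, and let $z$ be the candidate which minimizes $\delta_{xz}$ as computed in $\eta^*$. Passing from $\eta$ to $\eta^*$ changes all conductances, and hence all effective resistances, by a factor at most $e^{s\sqrt d}$. So $\delta_{xy}\geq\delta_{xz}-4s\sqrt d$ for every candidate $y$. By Lemma~\ref{reson}, the energy in question is at most
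\[
C_sN^4H_3\sum_{y\neq y'}e^{-\delta_{xy}/2}\,e^{-\delta_{xy'}/2}\,,
\]
where $y,y'$ range over the points of $\eta\cap B_1$ other than $x$. Condition on $\cG$ and on the marks, and integrate over the positions of $y$ and $y'$. Each integration gives a factor $CN^2/\ze$. We conclude by \eqref{NH}.
\end{proof}

\section{From the reduced network to the v.r.h.\ network}\label{back}

In this section $\eta$ comes from a single marked finite range SPP $\om$.

\subsection{The infinite volume limit}\label{limit}
The reduced network on $\R^d$ is stationary and ergodic under $n\Z^d$. For fixed $\beta$ it has bounded degrees and conductances in $[h,1]$. Call a potential \emph{admissible} if its gradient is a stationary square integrable function of $\eta$, with mean $na_i$ on the links between hubs in direction $i$. Let $\Sigma$ be the minimum of $\langle\sum_bc_b(\nabla_bu)^2\rangle$ over the admissible potentials. We denote again by $u$ the minimizer, and use the same notation $\cE_b$, $V$. The links between hubs alone give $\Sigma\geq hn^{2-d}>0$.

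For an admissible $u$ and a node $x$ in the cell $Q$ with center $x_Q$, set
\begin{equation}\label{um}
u_m(x):=u(x)+a\cdot x_Q-\big(\text{average of $u$ over the hubs of }B_m(Q)\big)\,.
\end{equation}
Then $u_m(x)-a\cdot x$ is stationary and square integrable. By the ergodic theorem, $\nabla u_m\to\nabla u$ in $L^2$ as $m\to\infty$. It follows that the potentials $a\cdot x+f(x)$, with $f$ a bounded local stationary function of $\eta$, are dense among the admissible ones.

We need the standard periodic approximation (cf.\ \cite{BP,CI})
\begin{equation}\label{period}
\lim_{L\to\infty}L^{-d}\,\E F=\Sigma\,,
\end{equation}
and we recall the argument. Local potentials can be used on the torus, with an error $O(L^{d-1})$. This bounds the limsup. For the liminf, view $\eta$ and the gradient of the torus minimizer from a uniformly chosen cell, take a limit point in law, and condition the limiting gradient on $\eta$. One obtains an admissible potential whose energy is at most the liminf.

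Now take a local potential with energy at most $\Sigma+\eps$. By orthogonality, its squared distance in the energy norm per unit volume is at most $\eps$ from the stationary minimizer, and at most $\eps+o(1)$ from the torus minimizer. Hence our bounds on expected sums of $\cE_b$ with bounded local weights pass to the limit. So does Lemma~\ref{matched}--(ii), with partners defined through the stationary minimizer. Indeed, the maximum in Definition~\ref{partner} is a Lipschitz function, in $L^1$, of the energies. In conclusion, \emph{Lemmas~\ref{drops} and~\ref{matched} hold in infinite volume}, with $\langle\sum\cdots\rangle$ and $\Sigma$ in place of $\E\sum\cdots$ and $\E F$.

In particular, for every cell $Q'$ and every $W\geq0$ determined in some $B_k(Q)$,
\begin{equation}\label{infV}
\E[V(Q')]\leq\ze^Ce^{C_1\ze}\Sigma\,,\qquad\E[WV(Q')]\leq h^{-5}(k+1)^d\,\E[W]\,\Sigma\,.
\end{equation}
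The second bound comes from Lemma~\ref{rare} with $B=B_k(Q)\cup Q'$, and from monotone convergence. These bounds are uniform in $Q'$. Hence they hold also for $V_{u_m}$, up to a constant factor independent of $m$.

\subsection{A comparison lemma}
Let $\om'$ be a marked SPP, jointly $n\Z^d$--stationary with $\om$ and with a bijection $x\mapsto x'$ from $\om$ onto $\om'$ which preserves the marks. Assume that, for all $\lambda>0$,
\begin{equation}\label{displ}
\E\big[e^{\lambda|x'-x|}\,\big|\,\om\big]\leq C_\lambda\qquad\text{for all }x\in\ho\,,
\end{equation}
with $C_\lambda$ independent of $\beta$. Let $\sigma'$ be the conductivity matrix of the v.r.h.\ network on $\om'$, and set
\begin{equation}\label{eps}
\eps:=\Sigma^{-1}\Big\langle\sum_{\{x,y\}\ {\rm regular}}\cE_{xy}\big(e^{|\xi_{x'y'}-\xi_{xy}|}-1\big)\Big\rangle\,.
\end{equation}

\begin{Lemma}\label{compare}
For $\beta$ large, $(1+\eps)^{-1}(1-e^{-c\ze})\,\Sigma\leq a\cdot\sigma'a\leq(1+\eps+e^{-c\ze})\,\Sigma$. The lower bound remains true if only the low points of $\om'$ are kept.
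\end{Lemma}

\begin{proof}
\emph{Upper bound.} Put $u'(x'):=u_m(x)$ if $x\in\eta$. For the other points $x$ of $\om$, let $u'(x')$ be the value of $u_m$ at the hub of the cell of $x$. By Remark~\ref{ext}, the energy of $u'$ bounds $a\cdot\sigma'a$ from above. As $m\to\infty$, the pairs forming a regular filament contribute at most $(1+\eps)\Sigma$. By \eqref{strong}, those forming a strong filament contribute at most $e^{-c_0\ze}\Sigma$.

Take any other pair $\{x,y\}$. Let $Q$ be the cell of $x$, and let $k$ be the smallest integer with $y\in B_k(Q)$. Then $\E[c_{x',y'}|\om]\leq Ce^{-\xi_{xy}}$ and $(u'(x')-u'(y'))^2\leq C(k+1)V_{u_m}(B_k)$. Suppose first that $B_k$ has no crowded cube. Then either $k\geq2$ or one of the two points is not low, so that $\xi_{xy}\geq K\ze\max\{1,k-1\}$. For given $Q$ and $k$ there are at most $\ze^C(k+1)^d$ such pairs. By the first bound in \eqref{infV}, all these pairs contribute at most $e^{-\ze}\Sigma$.

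For the remaining pairs we use $\xi_{xy}\geq n(k-1)$ and the second bound in \eqref{infV}, with $W:=\ho(B_k)^2\,\1(B_k\text{ has a crowded cube})$. Since $\E W\leq(k+1)^Ce^{-c\ze^{10}}$, they also contribute at most $e^{-\ze}\Sigma$.

\smallskip
\emph{Lower bound.} Let $u'(x')=a\cdot x'+f(x')$ be a test function in \eqref{var} for the low points of $\om'$, and let $\Sigma'$ be its energy. Define $\tilde u(x):=u'(x')$ for $x\in\eta$. At a hub, let $\tilde u$ take its value at the nearest point of $\eta$. The field $\tilde u(x)-a\cdot x$ is stationary and square integrable, so the conditional expectation of $\tilde u$ given $\eta$ is admissible. By minimality of $u$,
\begin{equation}\label{orth}
\Sigma=\Big\langle\sum_bc_b\,\nabla_bu\,\nabla_b\tilde u\Big\rangle\,.
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{displ} and \eqref{strong}, the filaments contribute at most
\[
\sqrt{\Sigma'}\;\Big\langle\sum_{b=\{x,y\}}\cE_b\,\frac{c_b}{c_{x',y'}}\Big\rangle^{1/2}\leq\sqrt{(1+\eps+e^{-c\ze})\Sigma\Sigma'}\,.
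\]

Consider now the links meeting a cell $Q$. Let $j\geq1$ be the smallest radius such that $B_j(Q)$ meets $\eta$. Then $\bbP(j\geq k)\leq Ce^{-ck^d}$. Put
\[
S_Q:=\sum_{x,y\in\eta}e^{-\dist(x,Q)}\,c_{x',y'}\big(u'(x')-u'(y')\big)^2\,,
\]
so that $\E S_Q\leq\ze^C\Sigma'$. The values of $\tilde u$ at the endpoints of these links come from points of $\eta$ within distance $Cj\ze$ from $Q$. Hence, by \eqref{displ}, $V_{\tilde u}(Q)\leq ZS_Q$ for a random variable $Z$ with $\E[Z|\om]\leq e^{Cj\ze}$. We apply the first bound in \eqref{infV} on the event $\{j\leq\ze^{7/5}\}$, and the second one on each event $\{j=k\}$ with $k>\ze^{7/5}$. We get
\[
h^2\,\E[ZV(Q)]\leq h^2e^{C\ze^{12/5}}\Sigma+Ch^{-3}\sum_{k>\ze^{7/5}}k^de^{Ck\ze-ck^d}\,\Sigma\leq h\Sigma\,.
\]
By the Cauchy--Schwarz inequality, the links contribute at most $\ze^C\sqrt{h\Sigma\Sigma'}$ to \eqref{orth}. The lower bound follows.
\end{proof}

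Taking $\om'=\om$ and $x'=x$, we find that every finite range SPP satisfies
\begin{equation}\label{same}
a\cdot\sigma(\beta)a=\big(1+O(e^{-c\ze})\big)\Sigma\,.
\end{equation}

\section{Proof of Theorem~\ref{teoA} and Proposition~\ref{sharp}}\label{proofA}

\subsection{Proof of Theorem~\ref{teoA}}
In the setting of Section~\ref{red}, let $\ho_1$ be the given SPP and let $\ho_0$ be the PPP with the same intensity. We work on the torus. Let $G(x,\eta)\geq0$ be the increase of $F$ when a low point is added to $\eta$ at $x$, averaged over its mark. A point of $\pi_1$ belongs to $\eta$ with probability $\theta p$, and a point of $\pi_0$ with probability $(1-\theta)p$. By Russo's formula,
\begin{equation}\label{russo}
\frac{d}{d\theta}\E F=p\,\E\sum_{x\in\pi_1}G(x,\eta\setminus\{x\})-p\,\E\sum_{x\in\pi_0}G(x,\eta\setminus\{x\})\,.
\end{equation}
Consider the terms with $x$ in a unit cube $q$ of a cell $Q$. Let $q^+\subset B_1$ be the $(R_1+1)$--neighborhood of $q$. Both $G(x,\eta\setminus\{x\})$ and $G(x,\eta\setminus q^+)$ lie in $[0,H_3]$. They coincide unless $q^+$ contains a point of $\eta$ other than $x$. The expected number of $x\in\pi_i\cap q$ for which this happens is at most $Cp$, and this number is independent of $H_3$. Moreover, $\eta\setminus q^+$ is independent of $\pi_i\cap q$. Finally, on $q$ the intensity measure of $\pi_i$ differs from $\rho\,dx$ by at most $Ce^{-c\ze^{10}}\leq p$ in total variation. Hence, for $i=0,1$,
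\[
\Big|\,\E\sum_{x\in\pi_i\cap q}G(x,\eta\setminus\{x\})-\rho\int_q\E\,G(x,\eta\setminus q^+)\,dx\,\Big|\leq Cp\,\E H_3(Q)\,.
\]
The integrals cancel in \eqref{russo}. By Proposition~\ref{AG},
\[
\Big|\frac{d}{d\theta}\E F\Big|\leq Cp^2n^d\sum_Q\E H_3(Q)\leq C\ze^{1-d}\,\E F\,.
\]
We integrate over $\theta\in[0,1]$ and let $L\to\infty$. By \eqref{period} and \eqref{same}, we obtain $a\cdot\sigma(\beta)a=(1+O(\ze^{1-d}))\sP(\beta)$, uniformly over the unit vectors $a$. As $\sigma(\beta)$ is symmetric, the theorem follows. \qed

\subsection{Proof of Proposition~\ref{sharp}}
Here $\alpha=0$ and $\beta=\ze^{d+1}$. Let $\rho$ be the intensity of the SPP in the statement and let $v$ be the translation vector. We build this SPP from a marked PPP $\om$ with intensity $\rho$. For each $x\in\ho$ with $E_x<1/2$, define $m_x\in[0,1]$ by $m_x-m_x^2/2=E_x$. Place a point with energy $m_x$ at $x$. Place a \emph{twin} at $x\pm v$, with a fair sign and with energy uniform on $[m_x,1]$. The values $m_x$ have intensity $\frac\rho2\cdot2(1-m)\,dm$, and $2(1-m)$ is the density of the minimum of two uniform variables. So the resulting marked SPP has the right law.

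We give both points of a pair the value at $x$ of the test function used for the upper bound in Lemma~\ref{compare}. The pairs $\{x,y\}$ which do not form a regular filament contribute $O(e^{-c\ze})\Sigma$, as in that proof. Take a regular filament and set $t:=\max\{t_x,t_y\}$. Since $2\beta(m_x-E_x)\geq t_x^2/(4\beta)$, the new conductance between $x$ and $y$ is at most $e^{-\xi_{xy}}e^{-t^2/(4\beta)}$. Given $\om$, each twin is low with probability at most $2p$. So the three filaments involving twins have mean conductance at most $Cp\,e^{-\xi_{xy}}+3e^{-K\ze}$. The last term is negligible by \eqref{infV}. Thus
\begin{equation}\label{twin}
a\cdot\sigma(\beta)a\leq\Big\langle\sum_{\{x,y\}\ {\rm regular}}\cE_{xy}\,e^{-t^2/(4\beta)}\Big\rangle+Cp\,\Sigma\,.
\end{equation}

For $\delta<c_0/2$, the regular filaments with $t\leq\delta\ze$ carry energy at most $C\delta\Sigma$. To see this, argue as in Lemma~\ref{matched}--(i), but integrate $e^{-\dist(\xi_{xy},\Theta)}$ over the positions first. This gives a factor $CN^2/\ze$. Indeed, the endpoints lie in different unit cubes, and by exchangeability of the unit cubes their joint density there is at most $2n^{-2d}$. The condition on the marks then gives a factor $C\delta$.

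Choose $\delta$ with $C\delta\leq1/2$. On the other regular filaments, $t^2/(4\beta)\geq\delta^2\ze^{1-d}/4$. Since $p=O(\ze^{-d})$, the right hand side of \eqref{twin} is at most $(1-c\ze^{1-d})\Sigma$. We conclude by \eqref{same}, applied to the PPP. \qed

\section{Proof of Theorem~\ref{teoB} and Corollary~\ref{cor}}\label{proofB}

A thinning can be absorbed into an atom of $\nu$ at $\infty$, for the given SPP as well as for the PPP. So we consider a perturbed lattice. We take $r_0=1$; in general one replaces unit cubes by cubes of side $r_0$ throughout. By Remark~\ref{ext} we can omit the shift $U$. Translating the configuration by a shift-invariant random vector does not affect \eqref{var}. Hence we can assume that the ergodic averages of $\Delta$ converge to $(1/2,\dots,1/2)$. This recentering preserves the exponential moments, by Jensen's inequality. We set $X_z:=z+\Delta_z$.

\subsection{Moving points orthogonally to a given direction}
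Let $q$ be an $s$--cube and let $v$ be a unit vector. Order the $s^d$ points $X_z$, $z\in q\cap\Z^d$, by increasing $v\cdot X_z$, with ties broken lexicographically. Cut $q$ into $s^d$ consecutive slices of unit volume by hyperplanes orthogonal to $v$. For $x$ in the $i$--th slice, let $T_v(x)$ be the $i$--th point. Put
\[
M_s(v):=\E\Big[s^{-d}\int_qe^{2|v\cdot(T_v(x)-x)|}\,dx\Big]\,.
\]
The map $T_v$ realizes the monotone coupling of the two projections on $v$, which is optimal for every convex cost. In particular, $M_s$ is continuous on the unit sphere. We write $dv$ for the uniform probability on the sphere.

\begin{Lemma}\label{direction}
We have $\lim_{s\to\infty}\int(M_s(v)-1)\,dv=0$.
\end{Lemma}

\begin{proof}
Compare $T_v$ with the map which sends $z+[0,1)^d$ to $X_z$. By optimality, the mean of $e^{4|v\cdot(T_v(x)-x)|}$ is bounded uniformly in $s$ and $v$. By uniform integrability, it is enough to show that the mean of $|v\cdot(T_v(x)-x)|$ over $x$, $\Delta$ and $v$ tends to zero.

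The cost of the monotone coupling is the $L^1$ distance between the distribution functions. Hence this mean equals $\|A_s\phi\|$, where $\|\cdot\|$ is the norm of $L^1(dv\otimes d\tau\otimes\bbP)$, with $\tau\in\R$, and
\begin{align*}
\phi(v,\tau,\Delta)&:=\1(v\cdot\Delta_0\leq\tau)-\int_{[0,1)^d}\1(v\cdot y\leq\tau)\,dy\,,\\
A_s\phi(v,\tau,\Delta)&:=s^{-d}\sum_{z\in[0,s)^d\cap\Z^d}\phi(v,\tau-v\cdot z,\Delta_{z+\cdot})\,.
\end{align*}
The operators $A_s$ are the averages of an action of $\Z^d$ by isometries. So they are contractions, and $\|A_s\phi-A_sA_m\phi\|\to0$ as $s\to\infty$ for fixed $m$. We have $\int\phi\,d\tau=v\cdot((1/2,\dots,1/2)-\Delta_0)$. By the ergodic theorem, $\int A_m\phi\,d\tau\to0$ in $L^1$ as $m\to\infty$.

It therefore suffices to prove that $\|A_s\tilde\phi\|\to0$ whenever $\int\tilde\phi\,d\tau\equiv0$. By density, we can take $\tilde\phi=\chi(v)G(\Delta)\psi(\tau)$, where the three factors are bounded and $\psi$ has compact support and zero integral. We can also drop $\chi$. The function $\Psi(r):=\int\psi(\tau)\psi(\tau+r)\,d\tau$ has compact support and zero integral. The density of the first coordinate of $v$ is continuous at $0$. Hence
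\[
\int\Psi(v\cdot z)\,dv=o(1/|z|)\qquad\text{as }|z|\to\infty\,.
\]
As a function of $\tau$, $A_s\tilde\phi$ is supported in an interval of length $Cs$. By the Cauchy--Schwarz inequality,
\[
\|A_s\tilde\phi\|^2\leq Cs^{1-2d}\sum_{z,z'\in[0,s)^d\cap\Z^d}\Big|\int\Psi\big(v\cdot(z-z')\big)\,dv\Big|\leq Cs^{1-2d}\big(s^d+o(s^{2d-1})\big)\,.
\]
This tends to zero, since $d\geq2$.
\end{proof}

\subsection{Proof of Theorem~\ref{teoB}}
Fix $s$. Let $\om$ be the marked jittered lattice, independent of $\Delta$, and let $x_z$ be its point in $z+[0,1)^d$. For $x,y$ in different $s$--cubes, let $v(x,y)$ be the unit vector pointing from the center of the $s$--cube of $x$ to the center of that of $y$.

We define a bijection $x\mapsto x'$ onto $\{X_z\}$, separately in each $s$--cube. Suppose that the cube contains a solitary point $x=x_{z_1}$ with a partner $y$, and write $T_{v(x,y)}(x)=X_{z_2}$. We then send $x_{z_1}$ to $X_{z_2}$ and $x_{z_2}$ to $X_{z_1}$. In all other cases $x_z$ is sent to $X_z$. The marks are carried along, and we call $\om'$ the result.

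We check that, given $\Delta$, the marks of $\om'$ are i.i.d.\ with law $\nu$. The directions $v(x,y)$ used above are $\cF$--measurable. Given $\cF$ and $\Delta$, the solitary points are independent and uniform in their $s$--cubes. Hence the labels $z_2$ are independent and uniform, exactly as the labels $z_1$ are. The marks which are not low play no role in the construction, so they remain i.i.d.\ with their conditional law. Thus $\om'$ is the marked perturbed lattice. Condition \eqref{displ} holds with constants depending on $s$, because $|x'-x|\leq s\sqrt d+\max_z|\Delta_z|$, the maximum being over the $s$--cube of $x$.

We now estimate the number $\eps$ in \eqref{eps}. By \eqref{displ} and Lemma~\ref{matched}--(ii), the unmatched filaments contribute at most $C_s/\ze$. For a matched filament, the conditional mean of $e^{|\xi_{x'y'}-\xi_{xy}|}-1$ given $\om$ is
\[
\Phi(x,y):=\E\Big[\exp\Big\{\big|\,|T_v(x)-T_{-v}(y)|-|x-y|\,\big|\Big\}\Big]-1\,,\qquad v=v(x,y)\,,
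\]
where the expectation is over $\Delta$ only. Set $\Phi:=0$ for two points in the same $s$--cube. This function is symmetric, invariant under $s\Z^d$ and bounded by $C_s$. Expand the Euclidean norm to first order and use the exponential moments of $\Delta$. For fixed $s$, as $|x-y|\to\infty$, we get
\[
\Phi(x,y)\leq\tfrac12\,\E\big[e^{2|v\cdot(T_v(x)-x)|}\big]+\tfrac12\,\E\big[e^{2|v\cdot(T_{-v}(y)-y)|}\big]-1+o(1)\,.
\]
The average of the right hand side over the two $s$--cubes is $\frac12(M_s(v)+M_s(-v))-1+o(1)$. We sum over the pairs of $s$--cubes and use the continuity of $M_s$. Lemma~\ref{matched}--(i) then gives
\[
\limsup_{\beta\to+\infty}\eps\leq C\int(M_s(v)-1)\,dv\,,
\]
with $C$ independent of $s$.

By \eqref{same} and Theorem~\ref{teoA}, both applied to the jittered lattice, $\Sigma/\sP(\beta)\to1$. We apply Lemma~\ref{compare}, let $\beta\to+\infty$, and then let $s\to\infty$ using Lemma~\ref{direction}. We obtain $a\cdot\sigma(\beta)a/\sP(\beta)\to1$ for every unit vector $a$, which is \eqref{univ}. \qed

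\subsection{Proof of Corollary~\ref{cor}}
By Theorems~\ref{teoA} and~\ref{teoB}, it is enough to consider the PPP. Let $\sigma_*$ be the conductivity of the PPP with intensity $1$ and mark law $\nu_*$. Define
\[
\mathsf A(z):=e^z\,\sigma_*(\beta_*)\,,\qquad\text{where }z=\big(\lambda_c^*\beta_*^{\alpha+1}\big)^{\frac1{\alpha+1+d}}\,.
\]
By Fact~\ref{fact}, $\ln\mathsf A(z)=o(z)$. Given $\rho$ and $\nu$, take $\beta_*:=\beta C_\nu\rho^{-1/(\alpha+1)}$, so that $z=\kappa\ze$.

Fix a large constant $\lambda$. In the two Poisson networks with parameters $(\rho,\nu,\beta)$ and $(1,\nu_*,\beta_*)$, keep only the points with $|t_x|\leq\lambda\ze$. For $\beta$ large, the remaining pairs $(x,t_x)$ form Poisson processes with the same intensity measure. So the two truncated networks have the same conductivity. Each of them contains all its low points. By Lemma~\ref{compare} with $x'=x$ and by monotonicity, the truncation changes each conductivity by a factor $1+O(e^{-c\ze})$. Hence $\sP(\beta)\sim\sigma_*(\beta_*)=\mathsf A(\kappa\ze)e^{-\kappa\ze}$. \qed

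\appendix

\section{Proof of Proposition~\ref{crit}}\label{app}

By scaling we take $\rho=1$. We first construct a bijection $z\mapsto z+\Delta_z$ from $\Z^d$ onto $\ho$, not necessarily stationary, such that
\begin{equation}\label{unif}
\sup_z\E\big[e^{\lambda|\Delta_z|}\big]<\infty\qquad\text{for all }\lambda>0\,.
\end{equation}
In case (i) it is given. In case (ii) we use the dyadic transport scheme of Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. For the PPP, this scheme was used to a similar end by Mark\'o and Tim\'ar \cite{MT}.

Fix nested tilings of $\R^d$ by cubes of side $2^k$, $k\geq0$, starting from the unit cubes and such that the tiles containing the origin exhaust $\R^d$. Let $\mu_k$ be the measure obtained by spreading the mass of $\ho$ uniformly in each tile of level $k$. Consider the tile of level $k+1$ containing $x$. Let $\delta_k(x)$ be the maximal distance from $1$ of the density of $\mu_k$ in this tile, truncated at $1$. Inside the tile, $\mu_k$ can be transported to $\mu_{k+1}$ with displacements at most $C2^k\delta_k(x)$. This is trivial if $\delta_k(x)\geq1/2$. Otherwise one equalizes the densities in one coordinate direction at a time, by monotone rearrangement. Composing these transports, for every $k$ we transport $\ho$ to $\mu_k$ in such a way that the mass at $x$ moves by at most
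\[
R(x):=C\Big(1+\sum_{i\geq0}2^i\delta_i(x)\Big)\,.
\]
The function $R$ is constant on unit cubes. Fix $\gamma\in(1,a_2/a_1)$. If $\delta_k(x)<2^{-\gamma(k-j)}$ for all $k\geq j$, then $R(x)\leq C'2^j$. Hence, by \eqref{conc}, for each deterministic $x$,
\begin{equation}\label{tail}
\bbP(R(x)>C'2^j)\leq C\sum_{k\geq j}\exp\big\{-c\,2^{a_2j}\,2^{(a_2-a_1\gamma)(k-j)}\big\}\leq C\exp\{-c\,2^{a_2j}\}\,.
\end{equation}
In particular, a.s.\ the density of $\mu_k$ tends to $1$ uniformly on bounded sets.

Join $x\in\ho$ to $z\in\Z^d$ when $|x-z|\leq R(x)+\sqrt d$. Since $a_2>1$, \eqref{tail} shows that the length of the longest edge at $z$ has all exponential moments, uniformly in $z$. The resulting bipartite graph is a.s.\ locally finite. Letting $k\to\infty$ in the above transport, we see that every finite set $S$, on either side of the graph, has at least $|S|$ neighbors. By Hall's theorem for locally finite graphs, there is a perfect matching. In both cases (i) and (ii), we choose the matching measurably by taking the first one in a lexicographic order. This gives \eqref{unif}.

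Finally, let $Z_m$ be independent of $\ho$ and uniform on $[0,m)^d\cap\Z^d$. The field $(\Delta_{z+Z_m})_z$ satisfies \eqref{unif} uniformly in $m$. It produces the configuration $\ho-Z_m$, which has the law of $\ho$. Any limit point in law of these fields is stationary and satisfies \eqref{unif}. By \eqref{unif}, the expected number of points with label $|z|>M$ in a given bounded set tends to zero as $M\to\infty$, uniformly in $m$. So the limiting field also produces a configuration with the law of $\ho$. As $\ho$ is stationary, adding the shift $U$ does not change this law. \qed

\end{document}
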